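\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage[mathscr]{eucal}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{mainlemma}[theorem]{Main Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Mat}{\mathrm{M}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\Fhat}{\widehat{F}}
\newcommand{\Ghat}{\widehat{G}}
\newcommand{\Rep}{\mathscr{R}}
\newcommand{\X}{\mathscr{X}}

\title[Representations of random one-relator groups]{Faithful eight-dimensional representations \\ of random one-relator groups}
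\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a random one-relator group on at least seven generators embeds in $\SU(8)$, with probability tending to one as the length of the relator grows. For any fixed number of random relators, the same holds with probability close to one if there are enough generators. These groups were known to be linear, but with no bound on the dimension independent of the length. The representations are generic deformations of the trivial one. Their faithfulness is read off from leading terms along a degeneration, which we locate using the Borsuk-Ulam theorem.
\end{abstract}

\maketitle

\section{Introduction}

Given a finitely presented group $G$ and a dimension $d$, the linear representations of $G$ form an affine algebraic set
\begin{equation*}
\Hom(G, \GL_d(\C)) = \left\{ \rho : G \longrightarrow \GL_d(\C) \right\},
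\end{equation*}
with one matrix variable for each generator and one matrix equation for each relator. When there are many more generators than relators, counting equations shows that this set is large. The count gives no information about whether any of its points is a faithful representation.

We study this problem for random groups. Fix integers $k \geq 2$ and $m \geq 1$, and choose words $r_1, \dots, r_m$ independently and uniformly among the cyclically reduced words of length $\ell$ in an alphabet $S$ of size $k$. We call $G = \langle S \mid r_1, \dots, r_m \rangle$ a \textit{random group with $k$ generators and $m$ relators of length $\ell$}; compare \cite{AO96}. A property holds \textit{asymptotically almost surely} if its probability tends to $1$ as $\ell \to \infty$.

Asymptotically almost surely, $G$ satisfies the $C'(1/6)$ small cancellation condition. The theorems of Wise \cite{Wis04}, Agol \cite{Ago13}, and Haglund-Wise \cite{HW08} then imply that $G$ is virtually special, and hence linear. A recent preprint \cite{Ope26} extends virtual specialness to all hyperbolic one-relator groups. The representation obtained in this way is induced from a subgroup of finite index, and its dimension depends on the presentation.

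Kozma-Lubotzky \cite{KL19} showed that such a dependence is unavoidable in Gromov's density model, where the number of relators grows with $\ell$. At any positive density and in any fixed dimension, asymptotically almost surely every representation has image of order at most two. For a fixed number of relators, the minimal dimension of a faithful representation is discussed by Button \cite[\S 4.5]{But16}, who records that it exceeds two for random groups with two generators and one relator. To our knowledge, it has not been decided for any pair $(k,m)$ with $k > m$ whether this dimension stays bounded as $\ell \to \infty$.

Our main result settles the question for one relator and at least seven generators.

\begin{theorem}
\label{thm:one}
Let $k \geq 7$. A random one-relator group with $k$ generators asymptotically almost surely embeds in $\SU(8)$ and in $\SL_8(\R)$.
\end{theorem}

The same dimension serves for any number of relators.

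\begin{theorem}
\label{thm:several}
For every $m \geq 1$ and $\varepsilon > 0$ there is $k_0$ with the following property. If $k \geq k_0$, then for all sufficiently large $\ell$ a random group with $k$ generators and $m$ relators of length $\ell$ embeds in $\SU(8)$ and in $\SL_8(\R)$ with probability at least $1 - \varepsilon$.
\end{theorem}

Both statements follow from a deterministic criterion, Theorem \ref{thm:main}, which applies to what we call alternating presentations. The proof uses neither cube complexes nor small cancellation theory. It does not reach random one-relator groups with at most six generators, and we do not claim that the dimension eight is optimal.

The idea is to deform a block diagonal representation of the free group, which does not satisfy the relators, by adding off-diagonal blocks weighted by powers of a parameter $\tau$. The weights are chosen so that, as $\tau \to 0$, only six of these blocks affect each relator. The six split into two triples, and either triple suffices to correct the failure of the relator. The other triple is then free to vary. This freedom is what allows us to show that the leading term in $\tau$ of a group element does not vanish.

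Shalen \cite{Sha79} used leading terms in a transcendental parameter to prove the linearity of certain amalgamated products, and the computation in \S\ref{ssec:leading} is of the same kind. In his setting, the amalgamated subgroup is abelian, and the parameter is introduced by conjugating one factor. Here the subgroups playing that role are not abelian, and the deformation has to be found by solving equations.

Brown \cite{Bro87} related the structure of a one-relator group to the extreme values of a character along the relator. Sapir-\v{S}pakulov\'a \cite{SS11} combined such a criterion with the smoothness of the planar Brownian convex hull, and with an argument inserting commutators into the relator, to prove that random one-relator groups with at least three generators are residually finite. Kielak-Kropholler-Wilkes \cite{KKW22} developed this method for several relators. We follow their strategy in \S\ref{sec:random}. Since we need a character with six simultaneous extrema, we add the Borsuk-Ulam theorem, and we use the theorem of Alexander-Eldan \cite{AE19} on Brownian convex hulls in higher dimensions.

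\section{Alternating presentations}
\label{sec:alternating}

We define the presentations to which our criterion applies, and put them in a standard form.

\subsection{Algebraic setting}
\label{ssec:setting}

Let $F$ be the free group on a set $S$ of $k$ generators. Let $r_1, \dots, r_m$ be reduced words, $m \geq 1$, and put $G = \langle S \mid r_1, \dots, r_m \rangle$. We call the presentation \textit{independent} if the exponent-sum vectors of the $r_i$ are linearly independent in $\R^k$. It is convenient to adjoin a free letter $t$, and to work with
\begin{equation*}
\Fhat = F * \langle t \rangle, \qquad \Ghat = G * \langle t \rangle.
\end{equation*}

The set $\Rep = \Hom(\Ghat, \GL_8(\C))$ is a fiber of the word map $(r_1, \dots, r_m) : \GL_8(\C)^{k+1} \to \GL_8(\C)^m$. At the trivial representation, the differential of this map is given by the matrix of exponent sums. So, for an independent presentation, the trivial representation is a smooth point of $\Rep$. It lies on exactly one irreducible component $\Rep_0$, called the \textit{canonical component}.

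\subsection{Heights}
\label{ssec:heights}

The \textit{vertices} of $r_i$ are its prefixes of length $0, 1, \dots, |r_i| - 1$, arranged in a circle. An \textit{occurrence} of a generator $s$ is a position in a relator carrying the letter $s$ or $s^{-1}$.

\begin{definition}
A \textit{height function} consists of a homomorphism $\chi : F \to \R$ vanishing on every $r_i$, together with constants $c_1, \dots, c_m \in \R$. The \textit{height} of a vertex $p$ of $r_i$ is $c_i + \chi(p)$. The \textit{height} of the occurrence displayed in $r_i = p\, s\, q$ is $c_i + \chi(p)$, and that of the occurrence displayed in $r_i = p\, s^{-1} q$ is $c_i + \chi(p s^{-1})$.
\end{definition}

\begin{definition}
\label{def:alternating}
The presentation is \textit{alternating} if there exist a height function and $3m$ distinct generators, called \textit{markers}, three of them assigned to each relator, such that:
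\begin{enumerate}
\item among all its occurrences in all the relators, each marker has a unique highest one and a unique lowest one, and these two \textit{extreme occurrences} are different;
\item the six extreme occurrences of the markers assigned to $r_i$ lie in $r_i$, and in their cyclic order they are alternately highest and lowest.
\end{enumerate}
\end{definition}

For example, suppose $S$ contains distinct generators $p, s_1, s_2, s_3$, and let $w_j, w_j'$ be any nonempty reduced words not involving $p$. The relator
\begin{equation*}
r = \prod_{j=1}^{3} (p s_j p^{-1})\, w_j\, (p^{-1} s_j p)\, w_j'
\end{equation*}
gives an alternating presentation, with $\chi$ the exponent sum of $p$.

From here through \S\ref{sec:main-lemma}, we fix an independent alternating presentation. Definition \ref{def:alternating} imposes strict inequalities on the height function, so after perturbing and scaling we may assume that $\chi$ and the $c_i$ are integral.

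\subsection{Magnus rewriting}

We use the standard rewriting process; see \cite[Ch.~IV]{LS77}. Extend $\chi$ to $\Fhat$ by $\chi(t) = 1$, and put
\begin{equation*}
s_n = t^n s\, t^{-n - \chi(s)} \qquad (s \in S,\ n \in \Z).
\end{equation*}
Then $s_n = t^n s_0 t^{-n}$. The element $t$ and the elements $s_0$ form a basis of $\Fhat$. The kernel $K$ of $\chi : \Fhat \to \Z$ is free on the $s_n$, which we call the \textit{letters} of $K$.

The conjugate $t^{c_i} r_i t^{-c_i}$ is obtained from $r_i$ by replacing each occurrence $s^{\pm 1}$ of height $n$ with $s_n^{\pm 1}$. The six extreme occurrences in $r_i$ become, up to sign and in cyclic order, letters
\begin{equation*}
x_i, \quad y_i, \quad x_i', \quad y_i', \quad x_i'', \quad y_i'',
\end{equation*}
where the $x$'s come from highest occurrences and the $y$'s from lowest ones. Each of these $6m$ letters appears exactly once in the whole list of rewritten relators.

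After a cyclic permutation, write the $i$-th rewritten relator as $u_i v_i$, where $u_i$ contains $x_i, y_i, x_i'$ and $v_i$ contains $y_i', x_i'', y_i''$, in this order. Thus $\Ghat$ is the quotient of $\Fhat$ by the relations $u_i v_i = 1$.

\subsection{Levels}

To each letter $s_n$ with $s$ a marker we attach two integers
\begin{equation*}
\alpha(s_n) = \alpha(s_0) - 2n, \qquad \beta(s_n) = \beta(s_0) - 2n.
\end{equation*}
Each marker accounts for exactly one of the $x$'s and one of the $y$'s, so these integers are determined by the normalization
\begin{equation*}
\beta(x_i) = \alpha(y_i) = \beta(x_i') = 0, \qquad \alpha(y_i') = \beta(x_i'') = \alpha(y_i'') = 1.
\end{equation*}
If $s$ is not a marker, put $\alpha(s_n) = -\infty$ and $\beta(s_n) = +\infty$.

\begin{definition}
Let $h \in \Z$. A letter $g$ is \textit{present at level $h$} if $\alpha(g) \leq h \leq \beta(g)$. Such a letter is \textit{upper} if $\beta(g) = h$, \textit{lower} if $\alpha(g) = h$, and \textit{neutral} otherwise. Let $K_h \subseteq K$ be the free group on the letters present at level $h$, and let $G_h$ be its image in $\Ghat$.
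\end{definition}

A letter present at level $h$ is present at level $h+1$ unless it is upper, and at level $h-1$ unless it is lower. Note also that $t K_h t^{-1} = K_{h-2}$.

\begin{lemma}
\label{lem:levels}
\begin{enumerate}
\item Every letter $g$ satisfies $\alpha(g) < \beta(g)$. In particular, it is present at some level.
\item At level $0$, the upper letters are the $x_i, x_i'$ and the lower letters are the $y_i$. At level $1$, the upper letters are the $x_i''$ and the lower letters are the $y_i', y_i''$.
\item We have $u_i \in K_0$ and $v_i \in K_1$. Hence the images of $u_i$ and $v_i$ lie in $G_0 \cap G_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $s$ be a marker, whose extreme occurrences have heights $N' < N$. Then $s_N$ is the only letter $s_n$ with $\beta(s_n) \in \{0,1\}$, and $\beta(s_n) \geq 2$ for $n < N$. Likewise, $s_{N'}$ is the only one with $\alpha(s_n) \in \{0,1\}$, and $\alpha(s_n) \leq -1$ for $n > N'$. In particular $\alpha(s_N) < \beta(s_N)$, which gives (1) because $\beta(s_n) - \alpha(s_n)$ does not depend on $n$. Statement (2) follows. So does (3), since only letters $s_n$ with $N' \leq n \leq N$ appear in the relators.
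\end{proof}

\section{A degenerating family}
\label{sec:family}

We construct representations of $\Ghat$ that tend to infinity in the canonical component as a parameter $\tau$ tends to zero.

\subsection{Representations of the free group}

We write an $8 \times 8$ matrix $M$ in $4 \times 4$ blocks $M_{11}$, $M_{12}$, $M_{21}$, $M_{22}$. The parameters are a number $\tau \in \C$, matrices $P_s, Q_s \in \GL_4(\C)$ for each $s \in S \cup \{t\}$, and matrices $X_s, Y_s \in \Mat_4(\C)$ for each marker $s$. We work near the \textit{base point} $o$, where $\tau = 0$, all $P_s = Q_s = I$, and all $X_s = Y_s = 0$.

Put $\theta = \diag(\tau I, I)$ and $L_t = \diag(P_t, Q_t)$. For $\tau \neq 0$, define a representation $\rho$ of $\Fhat$ by
\begin{equation*}
\rho(t) = \theta^{-2} L_t, \qquad
\rho(s_0) = \begin{pmatrix} P_s & \tau^{\beta(s_0)} X_s \\ \tau^{-\alpha(s_0)} Y_s & Q_s \end{pmatrix},
\end{equation*}
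where the off-diagonal blocks are zero if $s$ is not a marker. By Lemma \ref{lem:levels}(1), $\det \rho(s_0)$ extends to a holomorphic function that is nonzero near $o$. The conjugate $\rho_h = \theta^{-h} \rho\, \theta^h$ satisfies
\begin{equation}
\label{eq:letter}
\rho_h(s_n) = L_t^n \begin{pmatrix} P_s & \tau^{\beta(s_n) - h} X_s \\ \tau^{h - \alpha(s_n)} Y_s & Q_s \end{pmatrix} L_t^{-n}.
\end{equation}
Therefore the restriction of $\rho_h$ to $K_h$ extends holomorphically across $\tau = 0$, as a representation into $\GL_8(\C)$. At $\tau = 0$, it sends upper, lower, and neutral letters to block upper triangular, lower triangular, and diagonal matrices, respectively.

\subsection{Imposing the relations}

Put $U^i = \rho_0(u_i)$ and $V^i = \rho_1(v_i)^{-1}$. These are holomorphic near $o$, by Lemma \ref{lem:levels}(3). For $\tau \neq 0$, the relation $\rho(u_i v_i) = I$ says that $U^i = \theta V^i \theta^{-1}$, that is
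\begin{equation}
\label{eq:relations}
U^i_{11} = V^i_{11}, \qquad U^i_{22} = V^i_{22}, \qquad U^i_{12} = \tau V^i_{12}, \qquad V^i_{21} = \tau U^i_{21}.
\end{equation}
These equations also make sense at $\tau = 0$.

\begin{proposition}
\label{prop:family}
Near $o$, the solutions of Equations \eqref{eq:relations}, for $i = 1, \dots, m$, form a complex manifold on which $\tau$ is a submersion.
\end{proposition}

\begin{proof}
If all $P_s = Q_s = I$ and all $X_s = Y_s = 0$, then $U^i = V^i = I$ for every $\tau$. So $o$ is a solution, and the linearized equations at $o$ do not involve $d\tau$. Let $e_s(r_i)$ denote the exponent sum of $s$ in $r_i$. By Equation \eqref{eq:letter} and Lemma \ref{lem:levels}(2), the linearized equations are
\begin{equation*}
\sum_{s \in S} e_s(r_i)\, dP_s = 0, \quad \sum_{s \in S} e_s(r_i)\, dQ_s = 0, \quad dX_a \pm dX_{a'} = 0, \quad dY_b \pm dY_{b'} = 0,
\end{equation*}
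where $a \neq a'$ are the markers underlying $x_i, x_i'$, and $b \neq b'$ are those underlying $y_i', y_i''$. The presentation is independent, and different relators have different markers. Hence this system has full rank, and the implicit function theorem applies.
\end{proof}

Fix a neighborhood $\X$ of $o$ in this manifold that is a polydisc having $\tau$ as one coordinate. Both $\X_0 = \X \cap \{\tau = 0\}$ and $\X - \X_0$ are connected.

\begin{lemma}
\label{lem:canonical}
The representations of $\Ghat$ defined by the points of $\X - \X_0$ lie in $\Rep_0$.
\end{lemma}

\begin{proof}
Since $\X - \X_0$ is a connected complex manifold, its image lies in some irreducible component of $\Rep$. This component contains the representations $g \mapsto \theta^{-2\chi(g)}$ for all small $\tau \neq 0$. Being Zariski closed, it contains them for all $\tau \neq 0$. Taking $\tau = 1$ gives the trivial representation.
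\end{proof}

\section{Main result: faithful representations}
\label{sec:main}

We now state the criterion, and reduce it to a property of the limiting representations on $\X_0$.

\begin{theorem}
\label{thm:main}
Suppose that $G$ has an independent alternating presentation. Then for every $w \neq 1$ in $\Ghat$ there is $\rho \in \Rep_0$ with $\rho(w) \neq I$. Thus, outside a countable union of proper subvarieties, the points of the canonical component $\Rep_0$ are faithful.
\end{theorem}

\begin{corollary}
\label{cor:real}
A group with an independent alternating presentation embeds in $\SU(8)$ and in $\SL_8(\R)$.
\end{corollary}

\begin{proof}
Let $H$ be $\mathrm{U}(8)$ or $\GL_8(\R)$. By the submersion property in \S\ref{ssec:setting}, a neighborhood of the trivial representation in $\Hom(\Ghat, H)$ is a totally real analytic submanifold of $\Rep_0$ of real dimension $\dim_\C \Rep_0$. A proper subvariety of $\Rep_0$ meets it in a closed nowhere dense set. By Theorem \ref{thm:main} and Baire's theorem, there are faithful representations $\rho : \Ghat \to H$ arbitrarily close to the trivial one.

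For such a $\rho$, the principal eighth roots of the numbers $\det \rho(s)$, $s \in S \cup \{t\}$, define a character $\psi$ of $\Ghat$. Indeed, $\psi(r_i)$ is an eighth root of unity close to $1$. The representation $\psi^{-1}\rho$ takes values in $H$ and has determinant one. Its kernel is central in $\Ghat$, hence trivial, because $\Ghat$ is a nontrivial free product.
\end{proof}

\subsection{Blocks of the limiting representations}

The following statement is proved in \S\ref{sec:main-lemma}.

\begin{mainlemma}
\label{lem:main}
Let $h \in \Z$ and $w \in K_h$, and consider $M = \rho_h(w)$ as a function on $\X_0$. Each of the following holds at some point of $\X_0$.
\begin{enumerate}
\item The blocks $M_{11}$ and $M_{22}$ are invertible.
\item The block $M_{12}$ is invertible, provided that the image of $w$ is not in $G_{h+1}$.
\item The block $M_{21}$ is invertible, provided that the image of $w$ is not in $G_{h-1}$.
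\item We have $M \neq I$, provided that $w \neq 1$.
\end{enumerate}
\end{mainlemma}

Since $\X_0$ is connected, each conclusion then holds on a dense open subset of $\X_0$. In particular, finitely many of them can be arranged simultaneously.

\subsection{Leading terms}
\label{ssec:leading}

\begin{proof}[Proof of Theorem \ref{thm:main}, assuming Main Lemma \ref{lem:main}]
By Lemma \ref{lem:canonical}, it suffices to show that $\rho(w)$ is not identically $I$ on $\X - \X_0$. If $\chi(w) \neq 0$, the representation $g \mapsto \theta^{-2\chi(g)}$ shows this. So assume that $w$ lies in the image of $K$.

\textit{Step 1.} By Lemma \ref{lem:levels}(1), and allowing trivial factors, we can represent $w$ by a product
\begin{equation*}
w_0 w_1 \cdots w_n \qquad \left( w_j \in K_{h_j}, \quad h_0 = h_n = 0, \quad \epsilon_j = h_j - h_{j-1} = \pm 1 \right).
\end{equation*}
Choose one with $n$ minimal. If $h_{j-1} = h_{j+1}$, then the image of $w_j$ is not in $G_{h_{j-1}}$, since otherwise three consecutive factors could be replaced by one. If $n = 0$, then Main Lemma \ref{lem:main}(4) and continuity finish the proof. Assume $n > 0$.

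\textit{Step 2.} For $\tau \neq 0$,
\begin{equation*}
\rho(w) = \rho_{h_0}(w_0)\, \theta^{\epsilon_1} \rho_{h_1}(w_1)\, \theta^{\epsilon_2} \cdots \theta^{\epsilon_n} \rho_{h_n}(w_n).
\end{equation*}
At $\tau = 0$, the matrices $\theta$ and $\tau\theta^{-1}$ become $\Pi_{+1} = \diag(0, I)$ and $\Pi_{-1} = \diag(I, 0)$, respectively. Exactly half of the $\epsilon_j$ are negative. So $\tau^{n/2}\rho(w)$ extends holomorphically to $\X$, and on $\X_0$ it equals
\begin{equation}
\label{eq:leading}
\rho_{h_0}(w_0)\, \Pi_{\epsilon_1} \rho_{h_1}(w_1)\, \Pi_{\epsilon_2} \cdots \Pi_{\epsilon_n} \rho_{h_n}(w_n).
\end{equation}

\textit{Step 3.} For $0 < j < n$, the two projections adjacent to $\rho_{h_j}(w_j)$ select one of its blocks. If $\epsilon_j = \epsilon_{j+1}$, this is a diagonal block. If $(\epsilon_j, \epsilon_{j+1}) = (-1, +1)$, it is the upper right block, and the image of $w_j$ is not in $G_{h_j+1}$. If $(\epsilon_j, \epsilon_{j+1}) = (+1, -1)$, it is the lower left block, and the image of $w_j$ is not in $G_{h_j-1}$.

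By the main lemma, all the selected blocks are invertible at some point of $\X_0$. The first and last factors in \eqref{eq:leading} are invertible as well, so the product has rank four at that point. If $\rho(w)$ were identically $I$, this product would be zero.
\end{proof}

\section{Proof of the main lemma}
\label{sec:main-lemma}

We find points of $\X_0$ at which the whole group $K_h$ acts by block triangular matrices. At such a point, the off-diagonal block of $w$ is a Fox derivative of $w$, evaluated in a representation of the free group.

Because matrix algebras satisfy polynomial identities, a nonzero element of the group ring $\Z[\Fhat]$ can vanish in every representation of a given dimension. We first show that this does not happen for the elements we need, whose supports lie on two geodesics.

\subsection{Preparation: sums supported on two geodesics}

Word lengths in $\Fhat$ refer to the basis consisting of $t$ and the $s_0$. For $w \in \Fhat$, let $\Gamma(w)$ be the set of prefixes of the reduced word $w$. This is the vertex set of the geodesic from $1$ to $w$ in the Cayley tree.

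\begin{lemma}
\label{lem:coordinates}
For $w, q \in \Fhat$, the map $g \mapsto (|g|, |g^{-1}w|)$ is injective on $\Gamma(w) \cup \Gamma(w)q$.
\end{lemma}

\begin{proof}
Let $b$ be the vertex of $\Gamma(w)$ closest to $g$, and let $d$ be the distance from $b$ to $g$. Then $|g| = |b| + d$ and $|g^{-1}w| = |w| - |b| + d$, so these two numbers determine $b$ and $d$. If $d = 0$, then $g = b$. Otherwise $g = pq$ for some $p \in \Gamma(w)$. The geodesic from $p$ to $g$ spells $q$ and passes through $b$. Hence $p^{-1}b$ is the prefix of $q$ of length $|q| - d$. This determines $p$, and thus $g$.
\end{proof}

We view $\SU(2) \times \SU(2)$ as a block diagonal subgroup of $\GL_4(\C)$. A representation $\pi$ of $\Fhat$ into this subgroup makes $\Mat_4(\C)$ a $\Z[\Fhat]$-module, by $g \cdot Z = \pi(g) Z \pi(g)^{-1}$.

\begin{lemma}
\label{lem:nonvanishing}
Let $E \in \Z[\Fhat]$ be nonzero and supported on $\Gamma(w)q_1 \cup \Gamma(w)q_2$, where $w, q_1, q_2 \in \Fhat$. Then there exist $\pi : \Fhat \to \SU(2) \times \SU(2)$ arbitrarily close to the trivial representation, and $Z \in \Mat_4(\C)$ arbitrarily small, such that $E \cdot Z$ is invertible.
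\end{lemma}

\begin{proof}
Replacing $E$ with $Eq_1^{-1}$ and $Z$ with $q_1 \cdot Z$, we may assume that $q_1 = 1$. Write $E = \sum c_g g$ and $\pi = \sigma \oplus \sigma'$. Let $\xi$ belong to the quaternions $\mathbb{H} = \R \cdot \SU(2) \subseteq \Mat_2(\C)$. Then
\begin{equation*}
E \cdot \begin{pmatrix} 0 & \xi \\ \xi^* & 0 \end{pmatrix} = \begin{pmatrix} 0 & \eta \\ \eta^* & 0 \end{pmatrix}, \qquad \eta = \sum_g c_g\, \sigma(g)\, \xi\, \sigma'(g)^{-1} \in \mathbb{H},
\end{equation*}
and this matrix is invertible as soon as $\eta \neq 0$. Since $\eta$ is linear in $\xi$, the size of $\xi$ is immaterial.

Suppose that $\eta = 0$ for all $\xi \in \mathbb{H}$ and all $\sigma, \sigma'$ near the trivial representation. By Zariski density, the same holds for all $\xi \in \Mat_2(\C)$ and all $\sigma, \sigma' : \Fhat \to \SL_2(\C)$. Multiplying by $\sigma'(w)$, we get
\begin{equation}
\label{eq:identity}
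\sum_g c_g\, \sigma(g)\, \xi\, \sigma'(g^{-1}w) = 0.
\end{equation}

For each basis element $a$ of $\Fhat$, choose a rank one idempotent $N_a \in \Mat_2(\C)$, and put $N_{a^{-1}} = I - N_a$. We can arrange that the images of all these idempotents are distinct lines. Then $N_a N_b \neq 0$ unless $b = a^{-1}$. So the product $N(g)$ of these rank one matrices along a reduced word $g$ is nonzero; we put $N(1) = I$. Define $\sigma_T : \Fhat \to \SL_2(\C)$ by $\sigma_T(a) = TN_a + T^{-1}N_{a^{-1}}$. Then $\sigma_T(g)$ is a Laurent polynomial in $T$ with highest term $T^{|g|}N(g)$.

Substitute $\sigma = \sigma_T$ and $\sigma' = \sigma_{T'}$ in Equation \eqref{eq:identity}. By Lemma \ref{lem:coordinates}, exactly one $g$ in the support of $E$ maximizes $(|g|, |g^{-1}w|)$ in the lexicographic order. The coefficient of the corresponding monomial in $T, T'$ is $c_g N(g)\, \xi\, N(g^{-1}w)$. This is nonzero for a suitable $\xi$, a contradiction.
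\end{proof}

\subsection{Preparation: Fox derivatives}

We recall some facts from \cite{Fox53}. A \textit{derivation} on $K_h$ is a map $D : K_h \to \Z[K_h]$ with $D(gg') = D(g) + gD(g')$. Given a basis of $K_h$ and an element $g$ of this basis, $\partial/\partial g$ is the derivation equal to $1$ on $g$ and to $0$ on the other basis elements. Any derivation satisfies $D(w) = \sum_g (\partial w/\partial g) D(g)$, where the sum runs over the basis.

The element $\partial w/\partial g$ is the signed sum of the initial vertices of the $g$-edges crossed by the geodesic from $1$ to $w$ in the Cayley tree for this basis. These vertices are distinct. So $\partial w/\partial g \neq 0$ whenever $g$ appears in the reduced expression of $w$.

\begin{lemma}
\label{lem:support}
Let $w \in K_h$. With respect to the basis of letters, $\partial w/\partial s_n$ is supported on $\Gamma(w)t^{-n}$.
\end{lemma}

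\begin{proof}
Write $w$ as a reduced word in the letters, and substitute $t^j s_0 t^{-j}$ for each letter $s_j$. Only powers of $t$ cancel. So if the original word crosses the $s_n$-edge with initial vertex $p$, then the reduced word in $\Fhat$ crosses the $s_0$-edge with initial vertex $pt^n$.
\end{proof}

\subsection{Preparation: prescribing one level}

For $Z \in \Mat_4(\C)$ and $\pi : \Fhat \to \SU(2) \times \SU(2)$, put
\begin{equation*}
e^+(Z) = \begin{pmatrix} I & Z \\ 0 & I \end{pmatrix}, \qquad
e^-(Z) = \begin{pmatrix} I & 0 \\ Z & I \end{pmatrix}, \qquad
L(g) = \begin{pmatrix} \pi(g) & 0 \\ 0 & \pi(g) \end{pmatrix}.
\end{equation*}
In the next lemma, $\pi$ is not required to satisfy the relators.

\begin{lemma}
\label{lem:prescribe}
Let $h \in \{0,1\}$. Let $\mu : K_h \to \GL_8(\C)$ be a representation sending each upper letter $g$ to $e^+(Z_g)L(g)$, each lower letter $g$ to $e^-(Z_g)L(g)$, and each neutral letter $g$ to $L(g)$. Assume, for every $i$, that
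\begin{equation*}
\mu(u_i) \in e^-(\Mat_4(\C))\, L(u_i) \ \text{ if } h = 0, \qquad \mu(v_i) \in e^+(\Mat_4(\C))\, L(v_i) \ \text{ if } h = 1.
\end{equation*}
If $\pi$ is close enough to the trivial representation and the $Z_g$ are small enough, then $\rho_h = \mu$ on $K_h$ at some point of $\X_0$.
\end{lemma}

\begin{proof}
Take $\tau = 0$, $P_t = Q_t = \pi(t)$, and $P_s = Q_s = \pi(s_0)$. By Equation \eqref{eq:letter} and Lemma \ref{lem:levels}(2), the $6m$ remaining parameters $X_s, Y_s$ are, up to unitary factors, the off-diagonal blocks of the $3m$ upper and lower letters at level $0$ and of the $3m$ upper and lower letters at level $1$. We use the parameters of level $h$ to arrange $\rho_h = \mu$. It remains to solve Equations \eqref{eq:relations} with small values of the other parameters. At $\tau = 0$, these equations say that $\rho_0(u_i)$ is lower triangular, that $\rho_1(v_i)$ is upper triangular, and that their block diagonal parts are inverse to each other.

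Suppose $h = 0$. Then $\rho_0(u_i)$ is lower triangular with diagonal part $L(u_i)$. Collecting the block diagonal factors on the right, we have
\begin{equation*}
\rho_1(v_i) = e^-(B)\, e^+(A)\, e^-(B')\, L(v_i) = \begin{pmatrix} I + AB' & A \\ B + (I + BA)B' & I + BA \end{pmatrix} L(v_i),
\end{equation*}
where $B, A, B'$ are the parameters of $y_i', x_i'', y_i''$, up to signs and unitary factors.

Put $R = \pi(v_i u_i)^{-1}$. If $R = I$, take $A = B = B' = 0$. Otherwise, choose $J \in \SU(2) \times \SU(2)$ with $J^{-1}RJ = R^{-1}$, and take
\begin{equation*}
A = \|R - I\|^{1/2} J, \qquad B = (R - I)A^{-1}, \qquad B' = A^{-1}(R - I).
\end{equation*}
Then $I + AB' = I + BA = R$. Moreover $B' = (R^{-1} - I)A^{-1}$, so $B + RB' = 0$. Thus $\rho_1(v_i)$ is upper triangular with diagonal part $L(u_i)^{-1}$, as required. The matrices $A, B, B'$ have operator norm $\|R - I\|^{1/2}$, which tends to zero as $\pi$ tends to the trivial representation. Hence the solution lies in $\X_0$.

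For $h = 1$, exchange the two blocks, and exchange the roles of $u_i$ and $v_i$.
\end{proof}

\subsection{Proof of the main lemma: conclusion}

\begin{proof}[Proof of Main Lemma \ref{lem:main}]
Since $\rho_{h-2}(twt^{-1}) = L_t\, \rho_h(w) L_t^{-1}$, we may assume $h \in \{0,1\}$. Statement (1) holds at the base point. For (4), apply Lemma \ref{lem:nonvanishing} to $E = w - 1$, to find $\pi$ near the trivial representation with $\pi(w) \neq I$. Then apply Lemma \ref{lem:prescribe} to $\mu = L$.

\textit{Statement (3) for $h = 0$.} Since the image of $w$ is not in $G_{-1}$, the reduced word $w$ involves some lower letter $y_i$. Let $D = \partial/\partial y_i$. Then $D(w) \neq 0$, and by Lemmas \ref{lem:support} and \ref{lem:nonvanishing} we can choose $\pi$ near the trivial representation and $Z$ small with $D(w) \cdot Z$ invertible. The formula
\begin{equation*}
\mu(g) = e^-(D(g) \cdot Z)\, L(g)
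\end{equation*}
defines a representation of $K_0$ satisfying the hypotheses of Lemma \ref{lem:prescribe}. At the resulting point of $\X_0$, the block $M_{21} = (D(w) \cdot Z)\,\pi(w)$ is invertible.

\textit{Statement (2) for $h = 0$.} The letter $x_j'$ appears once in $u_j$, and does not appear in the other $u$'s. So the neutral letters, together with all the $x_j$, $y_j$, and $u_j$, form a second basis of $K_0$. The neutral letters, the $y_j$, and the $u_j$ have images in $G_1$; see Lemma \ref{lem:levels}(3). Hence the reduced expression of $w$ in the second basis involves some $x_i$.

Let $D$ be the Fox derivative with respect to $x_i$ in the second basis, so that $D(w) \neq 0$. The equations $D(u_j) = 0$ give $D(x_j') = 0$ for $j \neq i$, and $D(x_i') = \pm q$ for a single group element $q$. In terms of the basis of letters, therefore,
\begin{equation*}
D(w) = \frac{\partial w}{\partial x_i} \pm \frac{\partial w}{\partial x_i'}\, q.
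\end{equation*}
By Lemma \ref{lem:support}, this element satisfies the hypothesis of Lemma \ref{lem:nonvanishing}. Choose $\pi$ and $Z$ accordingly, and put
\begin{equation*}
\mu(g) = e^+(D(g) \cdot Z)\, L(g).
\end{equation*}
The derivation $D$ vanishes on the lower and neutral letters, and $\mu(u_j) = L(u_j)$ for every $j$. So Lemma \ref{lem:prescribe} applies, and gives a point of $\X_0$ where $M_{12} = (D(w) \cdot Z)\,\pi(w)$ is invertible.

\textit{The case $h = 1$.} Exchange $e^+$ with $e^-$, and replace $u_j, x_j, y_j, x_j'$ with $v_j, y_j', x_j'', y_j''$. The first argument then proves (2), and the second proves (3).
\end{proof}

This completes the proof of Theorem \ref{thm:main}.

\section{Random presentations}
\label{sec:random}

We deduce Theorems \ref{thm:one} and \ref{thm:several} from Corollary \ref{cor:real}, by showing that random presentations are likely to be alternating.

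\subsection{Zigzags}

We begin with a condition on vertices that is easier to arrange than Definition \ref{def:alternating}.

\begin{definition}
Given a height function, let $H^+$ and $H^-$ be the largest and smallest heights among the vertices of all the relators, and suppose $H^- < H^+$. A \textit{zigzag} for this height function is a choice of six vertices in each relator whose heights, in cyclic order, are alternately $H^+$ and $H^-$. Two zigzags, possibly for different height functions, are \textit{disjoint} if they share no vertex.
\end{definition}

The next lemma adapts the insertion argument of \cite{SS11, KKW22}.

\begin{lemma}
\label{lem:insertion}
Let $k \geq 3m + 4$. There is a constant $C = C(k,m)$ such that, for all $\ell$ and $N$, the probability that a random presentation has $N$ pairwise disjoint zigzags but is not alternating is at most $C/N$.
\end{lemma}

\begin{proof}
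\textit{Step 1.} We turn a zigzag into an alternating presentation. Choose $p \in S^{\pm 1}$ with $\chi(p) > 0$, and choose $3m$ further generators $s^{(i,j)}$, where $1 \leq i \leq m$ and $1 \leq j \leq 3$. At least three generators remain. For each vertex of the zigzag, pick one of the remaining generators that does not appear in the two letters adjacent to the vertex. Let $q$ be this generator or its inverse, chosen so that $\chi(q) \geq 0$. Writing $s = s^{(i,j)}$, insert the \textit{spikes}
\begin{equation*}
q\, p\, s\, p^{-1} s^{-1} q^{-1} \qquad \text{and} \qquad q^{-1} p^{-1} s\, p\, s^{-1} q
\end{equation*}
at the $j$-th high vertex and the $j$-th low vertex of $r_i$, respectively.

Inserting any subset of the spikes keeps the relators cyclically reduced. A spike has zero exponent sums, so its insertion or deletion does not affect the other heights, for any height function. The two new occurrences of $s$ in the first spike have heights $H^+ + \chi(q) + \chi(p)$ and $H^+ + \chi(q)$. Those in the second have heights $H^- - \chi(q) - \chi(p)$ and $H^- - \chi(q)$. All the old occurrences have heights in $[H^-, H^+]$. So inserting all $6m$ spikes gives an alternating presentation, with markers $s^{(i,j)}$.

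\textit{Step 2.} Let $\mathscr{B}$ be the set of presentations described in the statement. For each of them, and each of its $N$ disjoint zigzags, choose a subset of the spikes that is minimal among those whose insertion gives an alternating presentation. This subset is nonempty. Record the resulting presentation together with the positions of the inserted spikes. The record determines the original presentation and, by disjointness, the zigzag. We thus obtain $N|\mathscr{B}|$ different records.

\textit{Step 3.} Fix an alternating presentation, together with one choice of height function and markers for it. In any record of this presentation, each inserted spike contains one of the $6m$ extreme occurrences. Otherwise, deleting that spike would leave an alternating presentation, contrary to minimality. Each extreme occurrence either lies in no spike or occupies one of six positions in a spike. So the presentation appears in at most $7^{6m}$ records.

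The recorded relators have lengths between $\ell$ and $\ell + 36$. At least half of the $2k(2k-1)^{\ell-1}$ reduced words of length $\ell$ are cyclically reduced. Hence the number of recorded presentations is at most a constant, depending only on $k$ and $m$, times the number of presentations with relators of length $\ell$. The lemma follows.
\end{proof}

\subsection{The Brownian limit}
\label{ssec:brownian}

Zigzags make sense for reduced words that are not cyclically reduced. In the rest of this section, except in the final proof, we take the $r_i$ to be independent uniform \textit{reduced} words of length $\ell$. Conditioning on all of them being cyclically reduced multiplies the probability of any event by at most $2^m$.

Identify homomorphisms $F \to \R$ with vectors in $\R^k$. Let $W^i_\ell : [0,1] \to \R^k$ be the piecewise linear path whose value at time $j/\ell$ is $\sqrt{(k-1)/\ell}$ times the exponent-sum vector of the prefix of $r_i$ of length $j$. By the invariance principle for finite Markov chains, the paths $W^1_\ell, \dots, W^m_\ell$ converge in law to independent standard Brownian motions $W^1, \dots, W^m$; see \cite[Theorem 3.3]{SS11}. By Skorokhod's representation theorem, we may assume that they converge uniformly, almost surely.

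For $m \leq k$, the vectors $W^i(1)$ are almost surely linearly independent. So the presentation is asymptotically almost surely independent.

\begin{theorem}[{\cite{AE19}}]
\label{thm:AE}
For every $k \geq 2$, the convex hull of a standard Brownian path $W([0,1]) \subseteq \R^k$ is almost surely smooth. That is, it has exactly one supporting hyperplane at each boundary point.
\end{theorem}

\begin{lemma}
\label{lem:disjoint}
The following holds almost surely. Suppose that for infinitely many $\ell$ we are given two zigzags whose homomorphisms, suitably rescaled, converge to linearly independent vectors $\chi, \chi' \in \R^k$. Then the two zigzags are disjoint for all but finitely many of these $\ell$.
\end{lemma}

\begin{proof}
Otherwise, along a subsequence, they share a vertex of one relator $r_i$, at times converging to some $z \in [0,1]$. Each of $\chi$ and $\chi'$ then attains its maximum or its minimum over the path $W^i$ at the point $W^i(z)$. This gives two different supporting hyperplanes at that point, contradicting Theorem \ref{thm:AE}.
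\end{proof}

\subsection{Application: one relator}

The following is a cyclic version of a known fact about subspaces of $\R^\ell$; compare \cite{CFT08}.

\begin{lemma}
\label{lem:BU}
Let $E$ be a five-dimensional space of real functions on $\Z/\ell\Z$ containing no nonzero constant. Then some nonzero $f \in E$ takes its maximum and its minimum alternately at six points in cyclic order.
\end{lemma}

\begin{proof}
Suppose not, and place $\Z/\ell\Z$ on the circle $\R/2\pi\Z$. For $f \neq 0$ in $E$, the sets $\mathrm{Max}(f)$ and $\mathrm{Min}(f)$ where $f$ takes its extreme values are disjoint. By assumption, we can cut the circle at two or four points $z_j$, outside $\Z/\ell\Z$, so that the resulting arcs alternately avoid $\mathrm{Min}(f)$ and $\mathrm{Max}(f)$. Up to sign, $\prod_j \sin((z - z_j)/2)$ is then a trigonometric polynomial of degree at most two that is positive on $\mathrm{Max}(f)$ and negative on $\mathrm{Min}(f)$.

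Let $\mathscr{T}$ be the four-dimensional span of $\cos z$, $\sin z$, $\cos 2z$, $\sin 2z$. Dropping the constant term, we see that
\begin{equation*}
\mathscr{C}(f) = \Big\{ g \in \mathscr{T} ; \quad \min_{\mathrm{Max}(f)} g > \max_{\mathrm{Min}(f)} g \Big\}
\end{equation*}
is nonempty. This set is convex and does not contain $0$. Moreover $\mathscr{C}(-f) = -\mathscr{C}(f)$, and $\mathscr{C}(f) \subseteq \mathscr{C}(f')$ for all $f'$ near $f$. A partition of unity therefore gives a continuous map $\varphi$ from the unit sphere of $E$ to $\mathscr{T}$ with $\varphi(f) \in \mathscr{C}(f)$. Then $(\varphi(f) - \varphi(-f))/2$ lies in $\mathscr{C}(f)$, so it never vanishes. This contradicts the Borsuk-Ulam theorem for maps $S^4 \to \R^4$.
\end{proof}

\begin{proposition}
\label{prop:one}
Let $m = 1$ and $k \geq 7$. Almost surely, for every $N$ there are $N$ pairwise disjoint zigzags for all sufficiently large $\ell$.
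\end{proposition}

\begin{proof}
Fix $6N$ hyperplanes $E_j$ in general position in $\R^7 \subseteq \R^k$, so that a nonzero vector lies in at most six of them. Almost surely the path $W^1$ spans $\R^k$. So, for large $\ell$, no nonzero $\chi$ vanishing on $r_1$ gives constant heights. The elements of $E_j$ vanishing on $r_1$ form a space of dimension at least five. By Lemma \ref{lem:BU}, there is a zigzag whose homomorphism is a unit vector $\chi_{j,\ell} \in E_j$.

Suppose that the conclusion fails for infinitely many $\ell$. Along a subsequence of these, each $\chi_{j,\ell}$ converges to a unit vector $\chi_j \in E_j$. A line through the origin contains at most six of the $\chi_j$, so $N$ of them are pairwise linearly independent. By Lemma \ref{lem:disjoint}, the corresponding zigzags are eventually pairwise disjoint, a contradiction.
\end{proof}

\subsection{Application: several relators}

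A zigzag requires all the relators to have the same range of heights. With many generators this can be arranged, because the heights can be approximately prescribed.

\begin{proposition}
\label{prop:several}
Fix $m$. On an event whose probability tends to $1$ as $k \to \infty$, for every $N$ there are $N$ pairwise disjoint zigzags for all sufficiently large $\ell$.
\end{proposition}

\begin{proof}
\textit{Step 1.} Assume $k > 6m$. The increments $\Delta_{ij} = W^i(j/6) - W^i((j-1)/6)$, $1 \leq j \leq 6$, are almost surely linearly independent. Choose a unit vector $\chi_0$ orthogonal to all of them, depending measurably on them. Let $a = (a_{ij}) \in [1/2, 3/2]^{6m}$, with $j$ read modulo $6$, and let $\lambda \in [0,1]$. Define $\chi_a$ to be the vector in the span of the increments such that
\begin{equation*}
\langle \chi_a, \Delta_{ij} \rangle = (-1)^j a_{ij} - (-1)^{j-1} a_{i,j-1},
\end{equation*}
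and put $\chi_{a,\lambda} = \chi_a + (\lambda/k)\chi_0$. This vector is orthogonal to every $W^i(1)$.

Let $f_{i,a}$ be the piecewise linear function on $\R/\Z$ with value $(-1)^j a_{ij}$ at $j/6$. Consider the event that
\begin{equation}
\label{eq:event}
\sup_{a, \lambda, i, z} \left| a_{i0} + \langle \chi_{a,\lambda}, W^i(z) \rangle - f_{i,a}(z) \right| < \frac{1}{10}.
\end{equation}
The quantity inside the absolute value is the inner product of $\chi_{a,\lambda}$ with the difference between $W^i$ and its linear interpolation at the times $j/6$. This difference is independent of the increments. Conditionally on the increments, all the $\chi_{a,\lambda}$ lie in one subspace of dimension $6m+1$, and the projection of the difference to that subspace has a law not depending on $k$. On the other hand, the Gram matrix of the increments, divided by $k/6$, tends to the identity in probability as $k \to \infty$. So $\sup |\chi_{a,\lambda}| \to 0$ in probability. Hence the probability of \eqref{eq:event} tends to $1$. We work on this event.

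\textit{Step 2.} Let $\chi^\ell_{a,\lambda}$ be the projection of $\chi_{a,\lambda}$ to the orthogonal complement of the vectors $W^i_\ell(1)$. It converges to $\chi_{a,\lambda}$, uniformly in $a$ and $\lambda$. Give the vertex of $r_i$ at time $z$ the height $a_{i0} + \langle \chi^\ell_{a,\lambda}, W^i_\ell(z) \rangle$. This defines a height function, and for large $\ell$ the heights differ from $f_{i,a}(z)$ by less than $1/10$.

Fix $\lambda$. Let $H_{ij}(a)$ be the maximum of $(-1)^j$ times the height, over the vertices of $r_i$ whose times lie in the closed arc of radius $1/12$ about $j/6$. This is continuous in $a$, and $|H_{ij}(a) - a_{ij}| \leq 1/5$ for large $\ell$. By Brouwer's theorem, the self-map $a \mapsto (a_{ij} - H_{ij}(a) + 1)_{ij}$ of the cube has a fixed point.

At this fixed point, all $H_{ij}(a) = 1$ and all $a_{ij} \in [4/5, 6/5]$. On the arc about $j/6$ we have $(-1)^j f_{i,a} \geq -1/5$, so $(-1)^j$ times the height lies between $-3/10$ and $1$. The six arcs cover the circle. Thus $H^+ = 1$ and $H^- = -1$, and vertices realizing the $H_{ij}(a)$ form a zigzag.

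\textit{Step 3.} Apply Step 2 to $N$ distinct values of $\lambda$ in $(0,1]$. Suppose that the conclusion fails for infinitely many $\ell$, and pass to a subsequence along which the $N$ fixed points converge. Each limiting vector $\chi_{a,\lambda}$ has oscillation exactly $2$ on the path $W^1$. So two of these vectors can be proportional only if they agree up to sign. This is impossible, since their inner products $\lambda/k$ with $\chi_0$ are distinct and positive. Lemma \ref{lem:disjoint} now gives a contradiction.
\end{proof}

\subsection{Proof of Theorems \ref{thm:one} and \ref{thm:several}}

\begin{proof}
Let $k \geq 3m+4$, and let $\delta$ be the probability that the conclusion of Proposition \ref{prop:one} or \ref{prop:several}, respectively, fails. Thus $\delta = 0$ if $m = 1$ and $k \geq 7$, and for any fixed $m$ we have $\delta \to 0$ as $k \to \infty$. Return to cyclically reduced relators. By Fatou's lemma and Lemma \ref{lem:insertion}, for every $N$,
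\begin{equation*}
\limsup_{\ell \to \infty}\ \mathbb{P}(\text{the presentation is not alternating}) \leq 2^m \delta + C/N.
\end{equation*}
Let $N \to \infty$. The presentation is asymptotically almost surely independent, by \S\ref{ssec:brownian}. Both theorems now follow from Corollary \ref{cor:real}.
\end{proof}

The bound $k \geq 7$ comes from the need for many characters with six simultaneous extrema. We know of no obstruction for fewer generators, which suggests the following questions.

\begin{question}
Is there a single $d$ such that, whenever $k \geq m+2$, a random group with $k$ generators and $m$ relators asymptotically almost surely embeds in $\GL_d(\C)$? Can one take $d = 2$?
\end{question}

\begin{question}
Does the minimal dimension of a faithful representation stay bounded for random groups with two generators and one relator?
\end{question}

\end{document}
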